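# Central Limit Theorems for Quantum Ground States at Almost Every Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the law of $N^{-1/2}(A-\langle A\rangle)$ in a ground state of $H+\lambda A$, where $H$ and $A$ are sums of local terms for $N$ quantum spins or lattice fermions. We prove that, outside a set of couplings $\lambda$ of vanishing measure, this law is close to a Gaussian scale mixture. No spectral gap or decay of correlations is assumed, and the estimate is uniform over all interactions of bounded strength, sparse or dense. A studentized version has a standard normal limit, and finite-range systems obey a polynomial error bound. For translation-invariant systems with arbitrarily small random perturbations of the couplings, the mixture disappears: the fluctuations of all local observables converge jointly, together with their time evolution, to a free Bose field. The proof constructs an approximate conjugate momentum for $A$ from iterated commutators and uses it to integrate by parts.

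*MSC:* 82B10, 60F05. *Keywords:* quantum central limit theorem, gapless ground state, Gaussian scale mixture, fluctuation algebra, Hubbard model.

## 1 Introduction

Extensive observables of a quantum many-body system, such as its magnetization or its energy after a quench, are widely expected to have Gaussian fluctuations. Goderis, Verbeure and Vets [8, 9] proved that in sufficiently mixing states these fluctuations converge jointly to a Bose field. Matsui [15] gave verifiable mixing conditions for spin chains and treated the time evolution. Product states were studied in [10]. The strongest general result known to us is the Berry–Esseen theorem of Cramer, Brandão, Guţă, Alhambra and Scandi [4], who also raise the question of the weakest conditions for normality. In dimension $d$ their theorem needs correlations at distance $\ell$ to decay faster than $\ell^{-2d}$. For ground states, such decay is available when there is a spectral gap [11, 16].

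Gapless phases largely fall outside this theory. Even for free fermions on a line, density correlations decay only like $\ell^{-2}$. For the doped two-dimensional Hubbard model the required estimates are unknown. Other ground-state central limit theorems use special structure, such as the mean-field or Gross–Pitaevskii scaling of a Bose gas [2, 20]. This leaves a basic question open: *do ground states of general local Hamiltonians have Gaussian fluctuations?*

At an individual coupling the answer can be negative, as for an order parameter at a phase transition. We show that such failures are rare in every model. Specifically, we consider
$$\hat A=\frac{A-\langle A\rangle}{\sqrt N}\quad\text{in a ground state of}\quad H_\lambda=H+\lambda A, \tag{1.1}$$
and prove limit theorems that hold for most $\lambda$, with no information about the phase.

### 1.1 Main contributions

**1. A universal limit theorem.**
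- *Mixture limit.* For most $\lambda$, the law of $\hat A$ in every ground state is close to a Gaussian scale mixture (Theorem 2.1). The same holds for Gibbs states whose temperature tends to zero at any rate.
- *Pivotal limit.* Dividing by the square root of an explicit variance observable gives a standard normal limit (Theorem 2.2).
- *Rate.* For finite-range interactions the error is polynomial in $N$ (Theorem 2.3).

**2. Free Bose fields for generic interactions.**
- Theorem 3.1 gives the noncommutative central limit theorem, including dynamics, for almost every translation-invariant interaction in any dimension and any symmetry class.

**3. Applications and sharpness.**
- The results apply to the Hubbard model at any filling, to quantum spin glasses, and to the work done in a sudden quench.
- In Theorem 2.1, neither the mixture nor the low-temperature hypothesis can be dropped (Propositions 4.2 and 4.3).

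### 1.2 Organization

Section 2 treats one-parameter families, Section 3 treats generic interactions, and Section 4 gives applications. Section 5 outlines the argument and credits its ingredients. All proofs are in the appendices.

## 2 Main result

Let $\Lambda$ be a set of $N$ sites. The Hilbert space is either a tensor product of finite-dimensional spaces, one per site, or the Fock space of finitely many fermion modes per site. Let $\mathfrak A_X$ be the algebra of operators supported in $X\subseteq\Lambda$, taken even in the fermionic case. Operators with disjoint supports commute. For $\kappa\ge0$, set
$$\|B\|_\kappa=\inf\ \max_{x\in\Lambda}\sum_{X\ni x}e^{\kappa|X|}\|B_X\|,$$
where the infimum is over decompositions $B=\sum_{X\neq\emptyset}B_X$ with $B_X\in\mathfrak A_X$. Note that $\|B\|\le N\|B\|_0$.

**Assumption 2.1** (Bounded strength). $H$ and $A$ are self-adjoint, and $\|H\|_\kappa,\|A\|_\kappa\le J$ for fixed $\kappa,J>0$.

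As a working example, take $H=\sum_{x<y}J_{xy}\sigma^z_x\sigma^z_y$ and $A=\sum_x\sigma^x_x$. The assumption holds when $\max_x\sum_y|J_{xy}|$ is bounded. This allows bounded-degree graphs, summable long-range couplings and mean-field couplings, with arbitrary signs.

Fix a nonzero subspace $\mathcal K$ invariant under $H$ and $A$, such as the whole space or a particle-number sector. We take $\lambda\in[-1,1]$, which covers any bounded range after rescaling $A$. For $1\le\beta<\infty$, an *equilibrium state* is the Gibbs state of $H_\lambda$ on $\mathcal K$ at inverse temperature $\beta$. For $\beta=\infty$, it is any density matrix supported on the lowest eigenspace of $H_\lambda|_{\mathcal K}$. Given such a state $\rho$, write
$$\langle B\rangle=\operatorname{Tr}\rho B,\qquad \hat B=N^{-1/2}(B-\langle B\rangle),\qquad \mathcal LB=[H_\lambda,B].$$

Let $\mathcal G$ be the set of laws of $\sqrt S\,Z$, where $Z$ is standard normal and $S\ge0$ is independent of $Z$. With $W_1$ the Wasserstein distance, define
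$$\Delta_\rho(B)=\inf_{\mu\in\mathcal G}W_1\big(\mathrm{Law}_\rho(\hat B),\mu\big),\qquad \Delta(\lambda)=\sup_\rho\Delta_\rho(A).$$
Suprema over $\rho$ run over equilibrium states at $\lambda$. Those below are upper semicontinuous in $\lambda$ by compactness, hence measurable.

**Theorem 2.1.** *There are $\gamma_N\to0$ and $C<\infty$, depending only on $\kappa$ and $J$, such that under Assumption 2.1*
$$\int_{-1}^1\Delta(\lambda)\,d\lambda\le\gamma_N+C\beta^{-1/12}.$$

In particular, outside a set of couplings of measure at most $\sqrt{\gamma_N}$, every ground state satisfies $\Delta_\rho(A)\le\sqrt{\gamma_N}$.

The mixing variable can be measured. Given a self-adjoint $V$ and $\delta>0$, first measure $V$ with Gaussian error $\delta$, and then measure a self-adjoint $Y$. The outcomes $(\mathsf V,\mathsf Y)$ have the law
$$\mathbb E[f(\mathsf V)h(\mathsf Y)]=\int f(v)\operatorname{Tr}\big[g(v-V)\,\rho\, g(v-V)\,h(Y)\big]dv,\qquad g(v)=\frac{e^{-v^2/4\delta^2}}{(2\pi\delta^2)^{1/4}}. \tag{2.1}$$

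**Theorem 2.2.** *There are real odd polynomials $p_N$ and numbers $\delta_N\to0$, depending only on $N,\kappa,J$, with the following property. Under Assumption 2.1, use (2.1) with*
$$Y=\hat A,\qquad V=\frac1{2N}\big[A,\,p_N(\mathcal L)A\big],\qquad\delta=\delta_N.$$
*Then $|\mathbb Ee^{it\mathsf Y}-\langle e^{it\hat A}\rangle|\le|t|\delta_N/2$. For all $t\in\mathbb R$ and $a>0$, as $N,\beta\to\infty$,*
$$\int_{-1}^1\sup_\rho\Big|\langle e^{it\hat A}\rangle-\mathbb Ee^{-t^2\mathsf V_+/2}\Big|\,d\lambda\to0,$$
$$\int_{-1}^1\sup_\rho\Big|\mathbb E\Big[\mathbf 1_{\{\mathsf V\ge a\}}\big(e^{it\mathsf Y/\sqrt{\mathsf V}}-e^{-t^2/2}\big)\Big]\Big|\,d\lambda\to0.$$

A rate follows when the interactions have finite range.

**Assumption 2.2** (Finite range). $\Lambda$ has a metric whose balls satisfy $|\Lambda_{x,r}|\le\Gamma(1+r)^d$. Each of $B=H$ and $B=A$ is a sum of self-adjoint terms $B_X\in\mathfrak A_X$ with $\operatorname{diam}X\le R$ and $\max_x\sum_{X\ni x}\|B_X\|\le J$. Here $d$ and $R$ are positive integers.

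**Theorem 2.3.** *Under Assumption 2.2, there is $C=C(d,\Gamma,R,J)$ such that*
$$\int_{-1}^1\Delta(\lambda)\,d\lambda\le C\big(N^{-1/(48d+72)}+\beta^{-1/12}\big).$$
*For a sequence of such systems with $N_L\ge L$ sites and $\beta=\infty$, almost every $\lambda$ satisfies $\Delta_L(\lambda)\to0$ along a set of $L$ of density one.*

**Remark 2.1** (Comparison with [4]). Theorem 2 of [4] applies to any state with variance of order $N$ and sufficiently fast decay of correlations. When the decay is exponential, it gives a nearly optimal rate. Our rate is much weaker, and we use the equilibrium property. In exchange, we assume nothing about correlations, and Theorems 2.1 and 2.2 need no geometry.

**Remark 2.2** (Exceptional couplings). Take the Ising chain $H=-\sum\sigma^z_x\sigma^z_{x+1}$ with $A=\sum\sigma^z_x$. At $\lambda=0$, a symmetric ground state has $\hat A=\pm\sqrt N$, so some couplings must be excluded.

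## 3 Normal fluctuations for generic interactions

Consider identical sites on $\mathbb Z^d$. Let $\mathfrak g$ be a real vector space of self-adjoint local observables, invariant under translations and closed under $(a,b)\mapsto i[a,b]$. Examples are all local observables, or all those invariant under a given on-site symmetry. Choose a sequence $b_j\in\mathfrak A_{X_j}$ spanning $\mathfrak g$, with each $X_j$ finite and nonempty.

On the torus of side $L$, with $N=L^d$, let $S_L(a)$ be the sum of the $N$ translates of $a$. This is defined once $L$ exceeds the diameter of the support of $a$. Set
$$H_L=\sum_{j:\ \operatorname{diam}X_j<L}\lambda_jS_L(b_j).$$

**Assumption 3.1** (Generic couplings). The $\lambda_j$ are independent and uniform on compact intervals $I_j$ of positive length. For some $\kappa>0$,
$$\sum_j|X_j|\,e^{\kappa|X_j|}\,\|b_j\|\max_{u\in I_j}|u|<\infty.$$

The intervals may be arbitrarily short, and may be centered at the couplings of any finite-range model built from $\mathfrak g$. Let $\beta_L\in[1,\infty]$ tend to infinity, and let $\rho$ be a measurably chosen equilibrium state of $H_L$ on the whole space. For $a\in\mathfrak g$, write $\hat a=\widehat{S_L(a)}$ and $\hat a(t)=e^{itH_L}\hat a\,e^{-itH_L}$.

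**Theorem 3.1.** *Under Assumption 3.1, the following limits hold as $L\to\infty$, in probability with respect to the couplings.*

*(a) For $a,b\in\mathfrak g$ and $t\in\mathbb R$, the correlation $\langle\hat a(t)\hat b\rangle$ converges to a finite limit $Q_\lambda(a,b;t)$.*

*(b) For $a_1,\dots,a_m\in\mathfrak g$ and $t_1,\dots,t_m\in\mathbb R$,*
$$\big\langle e^{i\hat a_1(t_1)}\cdots e^{i\hat a_m(t_m)}\big\rangle\to\exp\Big(-\frac12\sum_jQ_\lambda(a_j,a_j;0)-\sum_{j<k}Q_\lambda(a_j,a_k;t_j-t_k)\Big).$$

*(c) The double commutator $\langle[\hat a,[H_L,\hat a]]\rangle$ converges. Almost surely, its limit is positive if and only if $Q_\lambda(a,a;0)>0$.*

The limits in (b) are the correlation functions of a free Bose field. Taking $m=1$ shows that every $\hat a$ is asymptotically normal, with variance $Q_\lambda(a,a;0)$. This is the conclusion of [8, 9, 15], obtained here on large tori without a mixing hypothesis. It covers symmetry classes, such as rotation-invariant half-integer spin chains, in which a unique gapped ground state is obstructed [1].

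## 4 Main applications

### 4.1 The Hubbard model and quantum spin glasses

Let $H=-\sum t_{xy}c^*_{x\sigma}c_{y\sigma}$, with a Hermitian hopping matrix whose absolute row sums are bounded. Let $A=U_0\sum_xn_{x\uparrow}n_{x\downarrow}$, and let $\mathcal K$ be any sector of fixed particle numbers. Theorems 2.1 and 2.2 describe the double occupancy for most interaction strengths $U=\lambda U_0$, at every filling. For finite-range hopping in dimension $d$, Theorem 2.3 gives a rate.

Likewise, in the working example of Section 2, the theorems describe the transverse magnetization for every realization of the couplings $J_{xy}$ obeying the row-sum bound. The exceptional set of fields may depend on the realization.

### 4.2 Work in a sudden quench

If $\lambda$ is suddenly changed to $\lambda'$, the work done on a ground state of $H_\lambda$ has, up to a shift, the law of $H_{\lambda'}$ in that state.

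**Corollary 4.1.** *Under Assumption 2.1 with $\beta=\infty$,*
$$\int_{-1}^1\sup_{|\lambda'|\le1}\sup_\rho\Delta_\rho(H_{\lambda'})\,d\lambda\to0\qquad(N\to\infty).$$

### 4.3 Sharpness

**Proposition 4.2** (Mixtures occur). *There is a translation-invariant nearest-neighbour chain such that, for every $\lambda$, the law of $\hat A$ in the normalized ground-space projection converges to $\frac12\mathcal N(0,v)+\frac12\mathcal N(0,v/2)$, where $v=(1+\lambda^2)^{-1}$.*

**Proposition 4.3** (Low temperature is needed). *For every square $N$ there are $H,A,\mathcal K$ satisfying Assumption 2.1, with $\kappa$ and $J$ independent of $N$, such that $\Delta(\lambda)\ge4e^{-4\beta}/(9\pi)$ for all $|\lambda|\le1$ and $1\le\beta<\infty$.*

## 5 Discussion and proof overview

The ground state of a harmonic oscillator is Gaussian because it is annihilated by $Y-iK$, where $Y$ and $K$ are suitably scaled position and momentum. We show that an extensive observable has an approximate momentum of this kind.

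**Road map and main ideas.**

1. **Integration by parts.** Suppose $Y-iK$ nearly annihilates the state, and $V=\frac i2[Y,K]$ nearly commutes with $Y$ and $K$. Then $Y$ is nearly Gaussian given $V$ (Lemma A.1). We use the characteristic-function form of Stein's method, as in [4, 15]. Carrying a random variance alongside the statistic, to obtain a pivot and a mixture limit, is a device from the theory of conditionally centered sums [3, 5].
2. **Constructing the momentum.** Ideally $iK=\operatorname{sgn}(\mathcal L)\hat A$. We approximate the sign by a polynomial, which keeps $K$ local (Lemma A.3), or by a smooth filter (Appendix B). Such filters come from quasi-adiabatic continuation [12].
3. **Low frequencies.** The approximation fails near frequency zero. The weight there is bounded by the susceptibility, in the manner of the sum-rule inequalities of [6, 19]. By concavity, the susceptibility is integrable in $\lambda$ (Lemma A.4).
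4. **Removing the mixture.** Randomizing all couplings makes spatial averages concentrate, as in spin glass theory [7]. Hence $V$ becomes a scalar.

Our results do not decide any prescribed coupling. They concern sums over whole finite systems, rather than windows in an infinite-volume state. We have not optimized the exponents.

## Appendix A Proof of the main result

Write $\|X\|_\rho=\langle X^*X\rangle^{1/2}$. Constants $C$ may change from line to line. They do not depend on $N$, $\beta$, $\lambda$, $\rho$ or $\varepsilon$.

### A.1 Approximately conjugate pairs

**Lemma A.1.** *Let $\rho$ be a density matrix, let $Y,K$ be self-adjoint, and put $V=\frac i2[Y,K]$. Suppose $\|[Y,V]\|,\|[K,V]\|\le\delta^2$ with $\delta>0$. Set*
$$\sigma=\|Y\|_\rho,\qquad\eta=\|Y-iK\|_\rho,\qquad\theta=\eta+\delta,$$
*and define $(\mathsf V,\mathsf Y)$ by (2.1).*

*(a) The law of $\mathsf V$ is that of $V$ convolved with $\mathcal N(0,\delta^2)$. Also $|\mathbb Ee^{it\mathsf Y}-\langle e^{itY}\rangle|\le|t|\delta/2$ and $|\langle V\rangle-\sigma^2|\le\sigma\eta$.*

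*(b) Suppose $\theta\le1$. For real measurable functions with $|G|\le1$ and $|\tau|\le T$,*
$$\Big|\mathbb E\Big[G(\mathsf V)\big(e^{i\tau(\mathsf V)\mathsf Y}-e^{-\tau(\mathsf V)^2\mathsf V_+/2}\big)\Big]\Big|\le2\theta(T+T^2).$$

*(c) $\inf_{\mu\in\mathcal G}W_1(\mathrm{Law}_\rho(Y),\mu)\le C(1+\sigma)\theta^{1/6}$, with $C$ absolute.*

*Proof.* Regard $\psi=\rho^{1/2}$ as a unit vector in Hilbert–Schmidt space, on which operators act by left multiplication. Let $\Psi(v)=g(v-V)\psi$, a unit vector in the corresponding $L^2(\mathbb R)$ space. The pair $(\mathsf V,\mathsf Y)$ has the joint law of the commuting operators $v$ and $Y$ in $\Psi$. The spectral theorem gives the law of $\mathsf V$ and the identity $\|(V-v)\Psi\|=\delta$.

The Fourier transform of $\Psi$ is $\tilde g(k)e^{-ikV}\psi$, where $\int k^2|\tilde g|^2dk=1/(4\delta^2)$. Moreover $\|[X,e^{-ikV}]\|\le|k|\|[X,V]\|$ for every $X$. Taking $X=e^{itY}$, for which $\|[X,V]\|\le|t|\delta^2$, gives the first inequality in (a). The second follows from $\langle V\rangle=\operatorname{Re}\langle Y\psi,iK\psi\rangle$. Taking $X=D:=Y-iK$ gives
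$$\|D\Psi\|\le\eta+2\delta^2/(2\delta)=\theta. \tag{A.1}$$

Since $D^*D=Y^2+K^2-2V$, we have $-V\le D^*D/2$. Applying this on $\{v<0\}$ yields
$$\mathbb E\mathsf V_-\le\theta^2/2+\delta. \tag{A.2}$$

For (b), assume $T\delta\le1$, since otherwise the bound exceeds $2$. For $u\in[0,1]$, put $s=u\tau(v)$ and
$$X=G(v)\,\tau(v)\,e^{-(1-u^2)\tau(v)^2v_+/2}\,e^{isY}.$$
Then $\|X\|\le T$, and $X$ commutes with $Y$. Hence
$$2XY-i[X,K]=XD+D^*X.$$
By (A.1), the right side has expectation in $\Psi$ of modulus at most $2T\theta$. Duhamel's formula gives
$$i[e^{isY},K]=2is\int_0^1e^{irsY}Ve^{i(1-r)sY}dr,$$
which differs from $2is\,e^{isY}V$ by at most $s^2\delta^2$ in norm. Replace $V$ by $v$, and then $v$ by $v_+$ using (A.2). This gives
$$\big|\langle X(Y-isv_+)\rangle_\Psi\big|\le T\theta+uT^2(2\delta+\theta^2/2)+u^2T^3\delta^2/2.$$
The left side is the modulus of the $u$-derivative of
$$\mathbb E\big[G(\mathsf V)\,e^{-(1-u^2)\tau(\mathsf V)^2\mathsf V_+/2}\,e^{iu\tau(\mathsf V)\mathsf Y}\big].$$
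Integrating over $u\in[0,1]$, and using $\delta\le\theta\le1$ and $T\delta\le1$, proves (b).

For (c), if $\theta>1$, take $\mu$ to be the point mass at zero. Otherwise let $\mu$ be the law of $\sqrt{\mathsf V_+}Z$. By (a) and (A.2), its second moment is at most $2(1+\sigma)^2$. By (a) and (b), the two characteristic functions differ by at most $3\theta(|t|+t^2)$.

Let $F_1,F_2$ be the two distribution functions. Apply Plancherel's identity and split the integral at $|t|=\theta^{-1/2}$:
$$\int|F_1-F_2|^2\le\frac1{2\pi}\int\frac{\min\{2,\,3\theta(|t|+t^2)\}^2}{t^2}\,dt\le C\theta^{1/2}.$$
Use Cauchy–Schwarz on $[-M,M]$ and second moments outside it to get
$$W_1=\int|F_1-F_2|\le CM^{1/2}\theta^{1/4}+3(1+\sigma)^2/M.$$
Take $M=(1+\sigma)\theta^{-1/6}$. ∎

### A.2 Constructing the conjugate observable

The following estimate is standard; compare [21].

**Lemma A.2.** *For $0\le\kappa'<\kappa$,*
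$$\|[B,B']\|_{\kappa'}\le\frac{2\|B\|_\kappa\|B'\|_\kappa}{\kappa-\kappa'}.$$
*Consequently, for $\mathcal L=[H,\cdot\,]$ we have $\|\mathcal L^nB\|_{\kappa/2}\le n!\,(4e\|H\|_\kappa/\kappa)^n\|B\|_\kappa$.*

*Proof.* Only commutators $[B_X,B'_{X'}]$ with $X\cap X'\ne\emptyset$ contribute. Fix a site $x$, and choose nearly optimal decompositions. Up to an arbitrarily small error, the terms with $x\in X$ contribute at most
$$2\|B'\|_\kappa\sum_{X\ni x}|X|e^{\kappa'|X|}\|B_X\|\le\frac{2\|B\|_\kappa\|B'\|_\kappa}{e(\kappa-\kappa')}.$$
The terms with $x\in X'$ obey the same bound, and $4/e<2$. For the second claim, iterate $n$ times with decrement $\kappa/(2n)$ and use $n^n\le e^nn!$. ∎

Let $\rho$ be an equilibrium state of a Hamiltonian $H$, with $\mathcal L=[H,\cdot\,]$. Let $B$ be self-adjoint and preserve $\mathcal K$. Take a common eigenbasis of $H$ and $\rho$ in $\mathcal K$, with eigenvalues $E_n$ and $\rho_n$, and define
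$$\nu_B=\sum_{m,n}\rho_n|\hat B_{mn}|^2\,\delta_{E_m-E_n}.$$
Then $\|h(\mathcal L)\hat B\|_\rho^2=\int|h|^2d\nu_B$ for any function $h$. For $\omega>0$ we have $\nu_B(-d\omega)=e^{-\beta\omega}\nu_B(d\omega)$, also when $\beta=\infty$. Set
$$f_\varepsilon(\omega)=\frac{\omega}{\sqrt{\omega^2+\varepsilon^2}},\qquad w_\varepsilon(B)=\|(1-f_\varepsilon(\mathcal L))\hat B\|_\rho,\qquad\sigma(B)=\|\hat B\|_\rho.$$
Both $w_\varepsilon$ and $\sigma$ are seminorms in $B$.

We use a classical approximation fact:

**(P)** For $c>0$, the functions $\omega^ne^{-c|\omega|}$, $n\ge0$, span a dense subspace of $C_0(\mathbb R)$.

Indeed, suppose a finite measure $\mu$ annihilates them. The Fourier transform of $e^{-c|\omega|}\mu$ is analytic in a strip and vanishes to all orders at zero. Hence $\mu=0$.

**Lemma A.3.** *Suppose $\|H\|_\kappa,\|B\|_\kappa\le J'$. There are $c,C>0$, depending only on $\kappa$ and $J'$, such that the following hold.*

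*(a) $\int\omega^2e^{2c|\omega|}d\nu_B\le C$, and $\sigma(B)\le w_1(B)+C$.*

*(b) For $0<\varepsilon\le1$ there are a real odd polynomial $p_\varepsilon$ and a constant $C_\varepsilon\ge1$, depending only on $\varepsilon,\kappa,J'$, such that $Y=\hat B$ and $K=-ip_\varepsilon(\mathcal L)\hat B$ satisfy the hypotheses of Lemma A.1 with*
$$\delta^2=C_\varepsilon N^{-1/2},\qquad\eta\le w_\varepsilon(B)+C\sqrt\varepsilon.$$

*Proof.* For odd $n$, stationarity of $\rho$ gives the sum rule
$$m_n:=\int\omega^nd\nu_B=\int_{\omega>0}\omega^n(1-e^{-\beta\omega})\,d\nu_B=\frac1{2N}\langle[B,\mathcal L^nB]\rangle. \tag{A.3}$$
By Lemma A.2, $m_n\le Cn!\,C_1^n$. Put $c=1/(6C_1)$. Since $\beta\ge1$, we have $1-e^{-\beta\omega}\ge\omega/(1+\omega)$ for $\omega>0$. Therefore
$$\int\omega^2e^{2c|\omega|}d\nu_B\le2\int_{\omega>0}\omega(1+\omega)e^{2c\omega}(1-e^{-\beta\omega})\,d\nu_B\le C\sum_{n\text{ odd}}\frac{(3c)^nm_n}{n!}\le C.$$
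The middle step uses $\omega(1+\omega)e^{2c\omega}\le C\sinh(3c\omega)$. The bound on $\sigma(B)$ follows from $|f_1(\omega)|\le|\omega|$.

By (P) and symmetrization, there is a real even polynomial $q$ with
$$|q(\omega)-(\omega^2+\varepsilon^2)^{-1/2}|\le\sqrt\varepsilon\,e^{c|\omega|}.$$
Put $p_\varepsilon(\omega)=\omega q(\omega)$. Then $K$ is self-adjoint, and part (a) gives the bound on $\eta$.

Finally, $[Y,V]$ and $[K,V]$ are $N^{-3/2}$ times double commutators of $B$ and $p_\varepsilon(\mathcal L)B$, up to a numerical factor. By Lemma A.2, these double commutators have operator norm at most $C_\varepsilon N$. ∎

### A.3 Low frequencies

**Lemma A.4.** *Fix $H,A,\mathcal K,\beta$. There is a function $\chi\ge0$ with $\int_{\mathbb R}\chi\,d\lambda\le2\|A\|/N$ such that, for all but finitely many $\lambda$, every equilibrium state of $H_\lambda$ satisfies*
$$w_\varepsilon(A)^2\le(\varepsilon+4/\beta)\chi(\lambda)\qquad\text{for all }\varepsilon>0.$$

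*Proof.* Let $F(\lambda)=-\beta^{-1}\log\operatorname{Tr}_{\mathcal K}e^{-\beta H_\lambda}$, or the lowest eigenvalue if $\beta=\infty$. This function is concave, piecewise analytic and $\|A\|$-Lipschitz. Thus $\chi=-F''/N$ satisfies the integral bound.

For $\beta<\infty$, Duhamel's formula gives
$$\chi=\int\frac{1-e^{-\beta\omega}}{\omega}\,d\nu_A,$$
with integrand $\beta$ at zero. We also have
$$\frac{\omega}{1-e^{-\beta\omega}}\le\omega_++\frac1\beta,\qquad(1-f_\varepsilon)^2\le4,\qquad(1-f_\varepsilon)^2\omega_+\le\varepsilon.$$
The last inequality holds because $1-f_\varepsilon\le\min(1,\varepsilon/\omega)$ for $\omega>0$. These inequalities prove the claim.

Now let $\beta=\infty$. Outside a finite set of $\lambda$, the lowest eigenvalue and its projection are analytic [13, Chapter II]. Any unit ground vector $\psi$ then extends locally to a smooth family of unit ground vectors. Differentiating $(H_\lambda-F)\psi=0$ gives
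$$(A-F')\psi=-(H_\lambda-F)\psi'.$$
Thus $(A-F')\psi$ is orthogonal to the whole ground space, and $F'=\langle\psi,A\psi\rangle$. Differentiating this last identity gives
$$-F''=2\big\langle(A-F')\psi,\,(H_\lambda-F)^{-1}(A-F')\psi\big\rangle.$$
So for every ground state, pure or mixed, $\nu_A$ lives on $(0,\infty)$ and $\chi=2\int\omega^{-1}d\nu_A$. The inequality $(1-f_\varepsilon)^2\le\varepsilon/\omega$ finishes the proof. ∎

### A.4 Proofs of Theorems 2.1 and 2.2

Apply Lemma A.3 to $H_\lambda$ and $B=A$, with $J'=2J$. Choose $\varepsilon_N\to0$ so slowly that $\delta_N:=C_{\varepsilon_N}^{1/2}N^{-1/4}\to0$, and put $p_N=p_{\varepsilon_N}$. The operator $V$ of Lemma A.1 is then the one in Theorem 2.2.

By Lemmas A.3 and A.4, outside a finite set of $\lambda$ and uniformly in $\rho$,
$$\sigma\le C(1+\chi)^{1/2},\qquad\theta\le C(1+\chi)^{1/2}\big(\varepsilon_N+\delta_N^2+\beta^{-1}\big)^{1/2}. \tag{A.4}$$
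Lemma A.1(c) gives
$$\Delta(\lambda)\le C(1+\chi)^{7/12}\big(\varepsilon_N+\delta_N^2+\beta^{-1}\big)^{1/12}. \tag{A.5}$$
Since $\int\chi\le2J$, integration proves Theorem 2.1.

The first assertion of Theorem 2.2 is Lemma A.1(a). For the two limits, apply Lemma A.1(b), first with $G=1$ and $\tau=t$, and then with $G=\mathbf 1_{\{v\ge a\}}$ and $\tau=t/\sqrt{v\vee a}$. Each integrand is at most $C_{t,a}\sup_\rho\theta$, and this is trivial when $\theta>1$. By (A.4), the integral of $\sup_\rho\theta$ tends to zero. ∎

## Appendix B Proof of Theorem 2.3

Assumption 2.2 implies Assumption 2.1 with $\kappa=1$ and a larger $J$. We use the Lieb–Robinson bound in the following form; see [14, 18] for spins and [17] for fermions. There are $C,v$, depending only on $d,\Gamma,R,J$, such that for every partial sum $H'$ of the terms of $H_\lambda$, and all $O\in\mathfrak A_X$ and $O'\in\mathfrak A_{X'}$,
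$$\big\|[e^{itH'}Oe^{-itH'},O']\big\|\le C|X|\,\|O\|\,\|O'\|\,e^{v|t|-\operatorname{dist}(X,X')}. \tag{B.1}$$

Take $Y=\hat A$ and $K=-if_\varepsilon(\mathcal L)\hat A$, with $0<\varepsilon\le1$. Then $\eta=w_\varepsilon(A)$. Let $\xi$ be the product of two independent standard normals, so that $\mathbb Ee^{iu\xi}=(1+u^2)^{-1/2}$. With $\alpha_t=e^{it\mathcal L}$,
$$\sqrt N\,K=\varepsilon^{-1}\,\mathbb E_\xi\,\alpha_{\xi/\varepsilon}\big(-i[H_\lambda,A]\big).$$

Write $-i[H_\lambda,A]=\sum_xO_x$, where $O_x$ is supported in $\Lambda_{x,2R}$ and $\|O_x\|\le C$. For integers $r\ge2R$, let $\alpha_t^{x,r}$ be the dynamics generated by the terms of $H_\lambda$ contained in $\Lambda_{x,r}$. The terms added in passing from $r$ to $r+1$ have total norm at most $C(1+r)^d$. They lie at distance at least $r-3R$ from $\Lambda_{x,2R}$. Duhamel's formula and (B.1) give
$$\|\alpha_t^{x,r+1}(O_x)-\alpha_t^{x,r}(O_x)\|\le Ce^{(v+1)|t|-r/2}.$$
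For $r\ge r_t:=\lceil4(v+1)|t|+2R\rceil$, this is at most $Ce^{-r/4}$. Telescope from $r_t$ and average over $t=\xi/\varepsilon$. We obtain $\sqrt NK=\sum_{x,r}K_{x,r}$, where $K_{x,r}$ is supported in $\Lambda_{x,r}$ and
$$\|K_{x,r}\|\le k_r:=C\varepsilon^{-1}\big(\mathbb P(r_{\xi/\varepsilon}=r)+e^{-r/4}\big).$$
Since $\xi$ has all moments,
$$\sum_rk_r\le C\varepsilon^{-1},\qquad\sum_r(1+r)^{2d}k_r\le C\varepsilon^{-2d-1}.$$
Similarly, $A$ is a sum over $x$ of bounded terms supported in $\Lambda_{x,R}$.

A double commutator of operators supported in balls of radii $r_1,r_2,r_3$ vanishes unless the union of the balls is connected by overlaps. This leaves at most $CN(1+r_1+r_2+r_3)^{2d}$ choices of centers. Use $(1+r_1+r_2+r_3)^{2d}\le C\sum_i(1+r_i)^{2d}$, and note that at most two of the three factors come from $K$. It follows that
$$\|[Y,V]\|,\ \|[K,V]\|\le\delta^2:=CN^{-1/2}\varepsilon^{-2d-2}.$$

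Choose $\varepsilon=N^{-1/(4d+6)}$, so that $\delta^2=C\varepsilon$. Then (A.4) and (A.5) hold with these values, and integration proves the bound.

For the last assertion, the bound gives $\sum_LL^{-1}\int\Delta_L\,d\lambda<\infty$. Hence $\sum_L\Delta_L(\lambda)/L<\infty$ for almost every $\lambda$. By Kronecker's lemma, the Cesàro means of the nonnegative sequence $\Delta_L(\lambda)$ tend to zero. This implies convergence to zero along a set of density one. ∎

## Appendix C Proof of Theorem 3.1

Here $\mathbb E$ averages over the couplings, $o_P(1)$ denotes convergence to zero in probability as $L\to\infty$, and $\mathcal L=[H_L,\cdot\,]$. Constants may depend on the intervals $I_j$ and on the observables involved.

Let $\mathfrak B$ be the real span of the sequences $(i\mathcal L)^nS_L(a)$, with $n\ge0$ and $a\in\mathfrak g$. Assumption 3.1 bounds $\|H_L\|_\kappa$ uniformly. By Lemma A.2, each $B\in\mathfrak B$ has uniformly bounded $\|B\|_{\kappa/2}$. Thus Lemma A.3 applies to $B$ with $\kappa/2$ in place of $\kappa$. Also, any double commutator of three operators $\hat B$, with $B\in\mathfrak B$, has norm $O(N^{-1/2})$.

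**Step 1: low frequencies.** Apply Lemma A.4 to $A=S_L(b_j)$, conditionally on the other couplings. For large $L$,
$$\mathbb E\,w_\varepsilon(S_L(b_j))^2\le2\|b_j\|(\varepsilon+4/\beta_L)/|I_j|.$$
The seminorm property extends this, up to a constant, to every $S_L(a)$. For $n\ge1$, Cauchy–Schwarz and Lemma A.3(a) give
$$w_\varepsilon\big((i\mathcal L)^nS_L(a)\big)^2\le C\,w_\varepsilon(S_L(a)).$$
Hence, for $B\in\mathfrak B$ and $0<\varepsilon\le1$,
$$\limsup_L\mathbb E\,w_\varepsilon(B)^2\le C\sqrt\varepsilon,\qquad\limsup_L\mathbb E\,\sigma(B)^2\le C. \tag{C.1}$$

**Step 2: commutators become scalars.** Let $F_L(\lambda)$ be the free energy, or the ground energy if $\beta_L=\infty$. The limit $e(\lambda)=\lim F_L(\lambda)/N$ exists by the usual argument:

- The free energy and the ground energy differ by $O(N/\beta_L)$.
- Discarding the terms with $j>m$ changes the energy per site by an amount that tends to zero as $m\to\infty$, uniformly in $L$.
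- Decoupling the remaining Hamiltonian into cubes of side $\ell$ changes the energy per site by $O_m(1/\ell+\ell/L)$, and ground energies of decoupled cubes add.

The function $e$ is concave in each coordinate. By Fubini's theorem, all its partial derivatives exist almost surely. By the variational principle, $\langle S_L(b_j)\rangle/N$ is a supergradient of $F_L/N$ in $\lambda_j$, so it converges almost surely to $\partial_je$. Together with the variance bound in (C.1), this shows that for each $a\in\mathfrak g$ there is a scalar $z_a(\lambda)$ with
$$\|S_L(a)/N-z_a(\lambda)\|_\rho=o_P(1). \tag{C.2}$$

We claim that for $B,B'\in\mathfrak B$ there is a scalar $z_{B,B'}(\lambda)$ with
$$\big\|[\hat B,\hat B']-z_{B,B'}(\lambda)\big\|_\rho=o_P(1). \tag{C.3}$$
Replace $H_L$ by its first $m$ terms in the definitions of $B$ and $B'$. By Lemma A.2 and Assumption 3.1, the resulting change in $[B,B']/N$ tends to zero in norm as $m\to\infty$, uniformly in $L$ and $\lambda$.

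For $a,b\in\mathfrak g$ and large $L$, we have $i[S_L(a),S_L(b)]=S_L(a')$. Here $a'\in\mathfrak g$ is the finite sum of $i[\tilde a,b]$ over the translates $\tilde a$ of $a$. So the truncated commutator is a fixed finite combination of operators $S_L(a)/N$, with coefficients polynomial in $\lambda_1,\dots,\lambda_m$. Applying (C.2) and then letting $m\to\infty$ proves (C.3).

**Step 3: one observable.** Fix $B\in\mathfrak B$ and write $\sigma=\sigma(B)$. Take $K$ from Lemma A.3(b), with $\varepsilon$ fixed. Since $\sqrt NK\in\mathfrak B$, (C.3) gives a scalar $v_\varepsilon(\lambda)$ with $\|V-v_\varepsilon\|_\rho=o_P(1)$.

The function $v\mapsto e^{-v_+/2}$ is Lipschitz, so Lemma A.1(a) and (b) yield
$$|\sigma^2-v_\varepsilon|\le\sigma\eta+o_P(1),\qquad\big|\langle e^{i\hat B}\rangle-e^{-\sigma^2/2}\big|\le C(1+\sigma)\eta+o_P(1).$$
By (C.1), $\limsup_L\mathbb E(1+\sigma)\eta\le C\varepsilon^{1/4}$. Since $\varepsilon$ is arbitrary, $\sigma^2$ is Cauchy in probability, and
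$$\langle e^{i\hat B}\rangle=e^{-\sigma(B)^2/2}+o_P(1). \tag{C.4}$$
By polarization and (C.3), $\langle\hat B\hat B'\rangle$ converges in probability for all $B,B'\in\mathfrak B$.

**Step 4: Weyl relations.** Write $\Omega(B)=e^{i\hat B}\rho^{1/2}$, a Hilbert–Schmidt unit vector. Let $X=\hat B$, $X'=\hat B'$ and
$$W(u)=e^{-iu(X+X')}e^{iuX}e^{iuX'}.$$
Double commutators are $O(N^{-1/2})$, so differentiation gives $W'(u)=-uW(u)[X,X']+O(N^{-1/2})$ for $u\in[0,1]$. As $[X,X']$ is anti-Hermitian, it follows that $W(1)=e^{-[X,X']/2}+O(N^{-1/2})$ in norm, as in [9]. By (C.3),
$$e^{i\hat B}\Omega(B')=e^{-\langle[\hat B,\hat B']\rangle/2}\,\Omega(B+B')+o_P(1). \tag{C.5}$$

**Step 5: time evolution.** Let $U_t=e^{it\mathcal L}$. It is unitary on Hilbert–Schmidt space, fixes $\rho^{1/2}$, and preserves $\|\cdot\|_\rho$.

*Claim.* Given $B\in\mathfrak B$, $t\in\mathbb R$ and $\gamma>0$, there is $B'\in\mathfrak B$ such that, for large $L$,
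$$\|U_t\hat B-\hat B'\|_\rho+\|U_t\Omega(B)-\Omega(B')\|\le\gamma \tag{C.6}$$
with probability at least $1-\gamma$.

Let $c$ be the constant of Lemma A.3 for $B$, and fix $0<\gamma'\le1$. Use (P) with $c/2$ to approximate $i\omega e^{is\omega}$ by polynomials, uniformly for $s$ between $0$ and $t$. By compactness, we can choose them of bounded degree and piecewise linear in $s$. By symmetrization, we can make them real polynomials in $i\omega$. Integrating in $s$ gives polynomials $q_s$, real in $i\omega$, with $q_0=1$ and
$$|q_s(\omega)-e^{is\omega}|+|\partial_sq_s(\omega)-i\omega q_s(\omega)|\le\gamma'e^{c|\omega|}.$$

Put $B_s=q_s(\mathcal L)B$ and $R_s=\partial_sB_s-i\mathcal LB_s$. These lie in a bounded subset of a finite-dimensional subspace of $\mathfrak B$. With $\sigma=\sigma(B)$, Lemma A.3(a) gives
$$\|\hat B_s-U_s\hat B\|_\rho+\|\hat R_s\|_\rho\le C\gamma'(1+\sigma),$$
where $C$ does not depend on $\gamma'$. In particular $\|\hat B_s\|_\rho\le C(1+\sigma)$. By Duhamel's formula,
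$$\frac d{ds}U_{-s}\Omega(B_s)=iU_{-s}\int_0^1e^{i(1-u)\hat B_s}\,\hat R_s\,e^{iu\hat B_s}\rho^{1/2}\,du.$$
The integrand has norm at most $\|\hat R_s\|_\rho+\|[\hat B_s,\hat R_s]\|_\rho+O(N^{-1/2})$. By (C.3) and Cauchy–Schwarz,
$$\|[\hat B_s,\hat R_s]\|_\rho\le2\|\hat B_s\|_\rho\|\hat R_s\|_\rho+o_P(1),$$
uniformly in $s$. Integrating in $s$ gives
$$\|U_t\Omega(B)-\Omega(B_t)\|\le C|t|\gamma'(1+\sigma)^2+o_P(1).$$
By (C.1), $\sigma$ is tight. Taking $\gamma'$ small and $B'=B_t$ proves the claim.

**Step 6: conclusion.** The first term of (C.6) and Step 3 show that $\langle\hat a(t)\hat b\rangle$ is Cauchy in probability. This proves (a).

For (b), write $X_j=\hat a_j(t_j)$. We show by downward induction on $l$ that there is $B\in\mathfrak B$ for which both
$$\Big\|\hat B-\sum_{j\ge l}X_j\Big\|_\rho\quad\text{and}\quad\Big\|e^{iX_l}\cdots e^{iX_m}\rho^{1/2}-e^{-\frac12\sum_{l\le j<k}\langle[X_j,X_k]\rangle}\,\Omega(B)\Big\|$$
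are as small as desired, with probability as close to one as desired, for large $L$. For $l=m+1$, take $B=0$. For the induction step, use
$$e^{i\hat a(t)}\Omega(B)=U_t\big(e^{i\hat a}\,U_{-t}\Omega(B)\big).$$
Apply (C.6) to $U_{-t}$, obtaining $B'$. Then apply (C.5), and finally apply (C.6) to $U_t$ and $S_L(a)+B'$. The new phase involves $\langle[\hat a,\hat B']\rangle$. By stationarity and Cauchy–Schwarz, this is close to $\langle[\hat a(t),\hat B]\rangle$, which completes the induction.

Now take $l=1$, pair with $\rho^{1/2}$, and use (C.4). Part (b) follows from (a) and the identity
$$\frac12\Big\langle\Big(\sum_jX_j\Big)^2\Big\rangle+\frac12\sum_{j<k}\langle[X_j,X_k]\rangle=\frac12\sum_j\langle X_j^2\rangle+\sum_{j<k}\langle X_jX_k\rangle.$$

For (c), let $B=S_L(a)$. By (A.3), the double commutator equals $2m_1$, which converges by (C.3). Cauchy–Schwarz and Lemma A.3(a) give $m_1\le C\sigma(B)$. Conversely, as in the proof of that lemma,
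$$\int\omega^2d\nu_B\le2m_1+2\sqrt{m_1m_3}\le C\sqrt{m_1}.$$
Since $|f_\varepsilon(\omega)|\le|\omega|/\varepsilon$, this gives $\sigma(B)\le w_\varepsilon(B)+C\varepsilon^{-1}m_1^{1/4}$. Pass to a subsequence on which $m_1$ and $\sigma(B)$ converge almost surely. Fatou's lemma and (C.1) give
$$\mathbb E\big[Q_\lambda(a,a;0)\,\mathbf 1_{\{\lim m_1=0\}}\big]\le C\sqrt\varepsilon.$$
Letting $\varepsilon\to0$ proves (c). ∎

## Appendix D Proofs of applications

*Proof of Corollary 4.1.* In a ground state of $H_\lambda$,
$$\hat H_{\lambda'}\rho^{1/2}=(\lambda'-\lambda)\hat A\rho^{1/2}.$$
Hence $\nu_{H_{\lambda'}}=(\lambda'-\lambda)^2\nu_A$, and so $w_\varepsilon(H_{\lambda'})\le2w_\varepsilon(A)$. Also $\|H_{\lambda'}\|_\kappa\le2J$. The argument of Section A.4 therefore applies to $B=H_{\lambda'}$, uniformly in $\lambda'$. ∎

*Proof of Proposition 4.2.* Give each site the space $\mathbb C^2\oplus\mathbb C^3$, and let $\Pi$ project onto the first summand. On the summand of spin $j\in\{\frac12,1\}$, let $h=S^x/j$ and $a=S^z/j$. Set
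$$H=\sum_xh_x+\sum_x(\Pi_x-\Pi_{x+1})^2,\qquad A=\sum_xa_x.$$
On each summand, $h+\lambda a$ has the simple lowest eigenvalue $-\sqrt{1+\lambda^2}$. Its eigenvector is a spin coherent state. In that state, $a$ has mean $-\lambda/\sqrt{1+\lambda^2}$ and variance $v/(2j)$.

The ground space is spanned by the two product states with the same $j$ at all sites. The classical central limit theorem in each of them gives the result. ∎

*Proof of Proposition 4.3.* Take $N=n^2$ spins one-half, with $A=\sum_x\sigma_x^z$ and $H=A^2/N$. Assumption 2.1 holds with $J=2e^{2\kappa}$. For each $y\in\{-n,-n+2,\dots,n\}$, choose one spin configuration with $A=ny$. Let $\mathcal K$ be the span of these configurations.

In the Gibbs state, $\hat A=y-\langle y\rangle$, and $y$ has weights proportional to $e^{-\beta(y+\lambda n/2)^2}$. These weights sum to at most $3$, and two consecutive ones are at least $e^{-4\beta}$. So the characteristic function $\varphi$ of $\hat A$ satisfies
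$$|\varphi(\pi)|=1,\qquad|\varphi(\pi/2)|\le1-\tfrac23e^{-4\beta}.$$
The characteristic function $\varphi_\mu$ of any $\mu\in\mathcal G$ is positive and nonincreasing on $[0,\infty)$. If $W$ is the $W_1$ distance from $\mu$ to the law of $\hat A$, then $|\varphi(t)-\varphi_\mu(t)|\le|t|W$. Therefore
$$1-\pi W\le\varphi_\mu(\pi)\le\varphi_\mu(\pi/2)\le1-\tfrac23e^{-4\beta}+\tfrac\pi2W.$$
This gives $W\ge4e^{-4\beta}/(9\pi)$. ∎
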